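\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,citecolor=blue,linkcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\sC}{\mathsf C}
\newcommand{\sA}{\mathsf A}
\newcommand{\sm}{\mathsf m}
\newcommand{\eps}{\varepsilon}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}.}

\title{Universal finite-size corrections for the two-component plasma on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

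\begin{document}

\begin{abstract}
We study the two-component plasma, or equivalently the massless sine-Gordon model, on a closed Riemannian surface at any temperature above collapse ($\beta<4\pi$). We prove that when the surface is dilated by $L$, the logarithm of the grand partition function contains the universal term $-\frac{\chi}{6}\log L$ conjectured by Jancovici, Manificat and Pisani. We also express the dependence of the constant term on the metric through the determinant of the Laplacian. As a consequence, we obtain the second moment sum rule for density correlations in the plane, which is the Zamolodchikov--Cardy sum rule with $\Delta c=1$. The proof combines Onsager-type moment bounds, Ginibre inequalities, and a geometric estimate for sign clusters of the field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

We first recall the conjecture on finite-size corrections for Coulomb systems. We then define the two-component plasma, discuss what is known about it, and state Theorems \ref{th:main} and \ref{th:sum}.

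\subsection{Universal finite-size corrections}
For a critical system of central charge $c$ on a surface of size $L$ and Euler characteristic $\chi$, conformal field theory predicts a term $\frac{c\chi}{6}\log L$ in the logarithm of the partition function \cite{CP}. A conducting Coulomb gas is not critical, but its electric potential has long range correlations. Following work of Forrester \cite{For}, Jancovici, Manificat and Pisani \cite{JMP} conjectured in 1994 that such a gas has the correction $-\frac{\chi}{6}\log L$, independently of its temperature and composition. This is the correction for a massless free field with the sign reversed.

The conjecture has been checked at the temperature where the gas is determinantal. For the two-component plasma, see \cite{FJM,JMP}. For the one-component plasma at that temperature, there are now expansions on general closed surfaces \cite{Bou,SY}. Our goal is to prove the conjecture for the two-component plasma on every closed surface, at every temperature at which the gas of point charges is stable.

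\subsection{The two-component plasma}
Let $\Sigma$ be a smooth, closed, connected Riemannian surface with area $|\Sigma|$ and distance $d$. Let $G$ be the Green's function of $-\Delta$ with mean zero, and let $\mathfrak m(x)=\lim_{y\to x}(G(x,y)+\frac1{2\pi}\log d(x,y))$. Throughout, we fix
\[
\beta\in(0,4\pi),\qquad \alpha=\frac{\beta}{4\pi}\in(0,1).
\]
The plasma coupling used in physics is $\Gamma=2\alpha$. The grand partition function of the neutral gas, with fugacity $\mu/2$ for each species, is
\begin{equation}\label{eq:Xi}
\Xi_\Sigma(\mu)=\sum_{n\ge0}\frac{\mu^n}{2^nn!}\sum_{\substack{q\in\{\pm1\}^n\\ \sum q_j=0}}\int_{\Sigma^n}e^{-\beta\sum_{j<k}q_jq_kG(x_j,x_k)-\frac\beta2\sum_j\mathfrak m(x_j)}\,dx.
\end{equation}
The integrals diverge for $\beta\ge4\pi$. If $L\Sigma$ denotes the surface with all distances multiplied by $L$, then
\begin{equation}\label{eq:scale}
\Xi_{L\Sigma}(\mu)=\Xi_\Sigma(L^{2-\alpha}\mu),
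\end{equation}
so it is enough to consider $\mu=1$. The earlier work closest to ours is the following.
\begin{itemize}
\item Stability and the leading term of the free energy have been studied rigorously in planar geometries \cite{Fr,FP,GP,LSZ}.
\item Jancovici \cite{Jan} observed that the conjecture on the sphere leads to a sum rule for density correlations in the plane. Jancovici, Kalinay and \v Samaj \cite{JKS} derived this sum rule, and from it the correction on the sphere, using a formal resummed Mayer expansion.
\item Debye screening was proved for small $\beta$ in \cite{Yang}, and the infinite volume sine-Gordon model at $\beta=4\pi$ was analyzed by bosonization in \cite{BW}. Recent screening results concern the lattice gas \cite{DL} and the marginal sine-Gordon model at $\beta=8\pi$ \cite{Bh}. The last paper also uses free boxes and association inequalities.
\end{itemize}
To our knowledge, neither the universal correction nor the sum rule has been proved for any $\beta<4\pi$.

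\subsection{The main results}
We write $\det'(-\Delta_\Sigma)$ for the zeta regularized determinant with the zero mode omitted.

\begin{theorem}\label{th:main}
For every $\beta\in(0,4\pi)$ there are constants $\mathfrak p,\mathfrak q\in\R$ and $\gamma>0$, depending only on $\beta$, with the following property. For every closed connected surface $\Sigma$ with Euler characteristic $\chi$, as $L\to\infty$,
\[
\log\Xi_{L\Sigma}(1)=\mathfrak p\,|\Sigma|L^2-\frac\chi6\log L+\frac12\log\frac{\beta\,{\det}'(-\Delta_\Sigma)}{2\pi|\Sigma|}+\mathfrak q\,\chi+O(L^{-\gamma}).
\]
\end{theorem}

For the second result, consider the gas in a planar square with grounded conducting walls. This means that we use the Dirichlet Green's function in \eqref{eq:Xi} and drop the neutrality constraint. As the square increases to $\R^2$, the one- and two-point densities of particles, counted without regard to sign, decrease to translation invariant limits (see \cite{FP} or Lemma \ref{le:gin}). We write these limits as $\mathsf n$ and $\mathsf n^2+\mathsf T(x-y)$.

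\begin{theorem}\label{th:sum}
For every $\beta\in(0,4\pi)$ and $\mu>0$,
\[
\int_{\R^2}\mathsf T(x)\,dx=\frac{\alpha\,\mathsf n}{2-\alpha},\qquad
\int_{\R^2}|x|^2\,\mathsf T(x)\,dx=\frac{1}{3\pi(2-\alpha)^2}=\frac1{12\pi(1-\Gamma/4)^2}.
\]
\end{theorem}

\begin{remark}
We add some comments on these statements.
\begin{enumerate}
\item Theorem \ref{th:main} says that, up to local factors, $\Xi$ is the reciprocal of the partition function of a free field with values in $\R/2\pi\Z$ and no winding. On a torus the constant term is completely explicit.
\item The second identity in Theorem \ref{th:sum} is the prediction of \cite{Jan,JKS}. The sum rule of Zamolodchikov and Cardy \cite{Zam,Car} identifies $3\pi(2-\alpha)^2\int|x|^2\mathsf T$ with the total decrease of the central charge along the sine-Gordon flow. The theorem shows that this quantity equals one.
\item The conjecture in \cite{JMP} also covers containers with walls and other Coulomb systems, which we do not treat. We also do not compute $\mathfrak p$ or $\mathfrak q$. A formula for $\mathfrak p$ is predicted in \cite{ST}.
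\end{enumerate}
\end{remark}

The strategy is to give the sine-Gordon field a mass and then switch off the interaction. This ends at a Gaussian integral, which produces the determinant and the logarithm. The work lies in showing that the free energy changes along the way only by multiples of the area and of $\chi$. Section \ref{sec:sg} sets up the models and the basic inequalities. Section \ref{sec:screen} proves screening estimates, and Section \ref{sec:mix} uses them to show that local observables hardly depend on boundary conditions. The theorems are proved in Sections \ref{sec:main} and \ref{sec:sum}.

\section{The sine-Gordon representation and correlation inequalities}\label{sec:sg}

This section introduces a family of sine-Gordon measures that is stable under cutting the domain, and collects the inequalities used to compare them. Constants $C,c>0$ may depend on $\beta$ and change from line to line.

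\subsection{The models}
A \emph{model} consists of a domain $D$ and two bounded piecewise continuous functions $\mu,s\ge0$ on $D$, the fugacity and the squared mass. The domain is a closed surface, a rectangle with Dirichlet or Neumann boundary conditions, or a finite disjoint union of such rectangles. After a dilation, we may assume that our surfaces have injectivity radius at least one.

Under $\E$, let $\phi$ be the centered Gaussian field with covariance $\sC=\beta(-\Delta+s)^{-1}$. On a closed or Neumann component with $s=0$, the average of $\phi$ is uniform on $(-\pi,\pi]$ and independent of the mean zero part. On such a component we only use observables invariant under $\phi\mapsto\phi+2\pi$, and $e^{i\phi(f)}$ is assigned expectation zero when $\int f\notin\Z$. This is the limit of the models with $s>0$ as $s\downarrow0$.

Let $\phi_\eps(x)$ be the average over the circle of radius $\eps$ around $x$, and define
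\[
U_1(h)=\int h\,\wick{\cos\phi}=\lim_{\eps\to0}\int h\,\eps^{-\alpha}\cos\phi_\eps,\qquad
U_2(h)=\int h\,\wick{\phi^2}=\lim_{\eps\to0}\int h\,(\phi_\eps^2+2\alpha\log\eps).
\]
Points within $\eps$ of the boundary are omitted from the integrals. Expectation in the model is
\[
\av{F}=Z^{-1}\E[Fe^{U_1(\mu)}],\qquad Z=\E[e^{U_1(\mu)}].
\]
On a closed surface with $s=0$ and constant $\mu$, expanding the exponential gives $Z=\Xi_\Sigma(\mu)$.

In a chart where the metric is $e^{2\sigma}|dy|^2$, the intrinsic Wick products are given in terms of the flat ones by
\begin{equation}\label{eq:conf}
O_1^\sigma=e^{-\alpha\sigma}\wick{\cos\phi},\qquad O_2^\sigma=\wick{\phi^2}+2\alpha\sigma.
\end{equation}
The Dirichlet energy is conformally invariant, so in the chart the model is flat with parameters $(\mu e^{(2-\alpha)\sigma},se^{2\sigma})$.

\subsection{Onsager inequalities and moment bounds}
For $x_1,\dots,x_n\in D$, put
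\[
\varrho_j=\min\Big\{1,\ d(x_j,\partial D),\ \min_{k\ne j}d(x_j,x_k)\Big\}.
\]
The following is a version of the bounds in \cite{GP,JSW}. The treatment of a point that is not integrated over is due to Karrila, Virtanen and Webb \cite{KVW}. We give a proof in Appendix \ref{app:ons}.

\begin{lemma}\label{le:ons}
For a bounded function $f$ and $q_j\in\{\pm1\}$, uniformly in $\eps$,
\begin{equation}\label{eq:ons}
0\le\E\Big[e^{i\phi(f)}\prod_{j=1}^n\eps^{-\alpha}e^{iq_j\phi_\eps(x_j)}\Big]\le C^n\prod_{j=1}^n\varrho_j^{-\alpha},
\qquad \int_{D^n}\prod_{j=1}^n\varrho_j^{-\alpha}\,dx\le C^nn^{\alpha n/2}.
\end{equation}
The second bound also holds if $x_1$ is held fixed at distance at least one from $\partial D$. The constant depends only on $D$, $\|s\|_\infty$ and $\|f\|_\infty$.
\end{lemma}

By dominated convergence, the limit defining $U_1$ exists in $L^2$, and all exponential moments converge. Moreover, expanding $\E[e^{i\phi(f)}e^{U_1(\mu)}]$ in powers of $\mu$ gives a convergent sum of integrals with nonnegative integrands. We call this the \emph{Coulomb expansion}. It shows in particular that $Z\ge1$ and that $Z$ increases with $\mu$.

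On a rectangle with $\sC$ finite, we also use the nearest neighbor discretization on $\delta\Z^2$. Here $U_1(\mu)$ becomes $c_0\delta^{2-\alpha}\sum_x\mu(x)\cos\phi_x$, where $c_0$ is fixed by the diagonal asymptotics of the lattice Green's function. The proof of \eqref{eq:ons} applies on the lattice with $\varrho_j\vee\delta$ in place of $\varrho_j$. The Coulomb expansion therefore converges term by term, with a summable bound, as $\delta\to0$. Thus the joint laws and moments of finitely many averages of $\phi$ converge, and so do the exponential moments of $U_1$.

\subsection{Ginibre inequalities}
We say that a model $\nu_1$ is \emph{stiffer} than $\nu_2$, and write $\nu_1\succeq\nu_2$, if $\sC_1\le\sC_2$ as quadratic forms and $\mu_1\ge\mu_2$. Recall that
\[
(f,\sC f)=\beta\sup_g\Big\{2(f,g)-\int(|\nabla g|^2+sg^2)\Big\}.
\]
Hence a model becomes stiffer if we increase $s$, or if we force the field to vanish outside a subdomain. It becomes softer if we cut the domain and impose Neumann conditions on both sides of the cut. The pieces are then independent, and we may discard those we do not need. Two such models are compared using the same regularization, omitting points within $\eps$ of the cuts. Below, $f$ may be any linear functional that is continuous on $H^1$ of the pieces.

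The next lemma is Ginibre's argument \cite{Gin}, applied to Coulomb gases in \cite{FP}. Item (3) has a counterpart for discrete Gaussians in \cite{RSD}.

\begin{lemma}\label{le:gin}
Let $\nu_1\succeq\nu_2$, let $\phi^1,\phi^2$ be independent samples, and put $u=(\phi^2+\phi^1)/2$ and $v=(\phi^2-\phi^1)/2$. Then
\begin{equation}\label{eq:K}
\mathcal K(F,F')=\av{F(u)\overline{F'(v)}}
\end{equation}
is a positive semidefinite form. Consequently:
\begin{enumerate}
\item expectations of products of the functions $\cos\phi(f)$ increase with stiffness;
\item $\av{e^{\phi(f)}}$ and $\av{\phi(f)^2}$ decrease with stiffness, and $\av{e^{\phi(f)}}\le e^{(f,\sC f)/2}$;
\item $\av{e^{\phi(f)}}\ge e^{\av{\phi(f)^2}/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may add a small mass to both models and regularize the cosines. Let $\chi_a(f)=\av{e^{i\phi(f)}}_a$. On the functions $e^{2iu(f)}$, the form \eqref{eq:K} has the kernel
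\begin{equation}\label{eq:kernel}
(f,g)\mapsto\chi_1(f+g)\chi_2(f-g).
\end{equation}
Without interaction this has the form $A(f)A(g)e^{(f,(\sC_2-\sC_1)g)}$, which is positive semidefinite. The two interactions add up to an integral of
\[
(\mu_1+\mu_2)\cos u\cos v+(\mu_1-\mu_2)\sin u\sin v,
\]
so expanding their exponential preserves positivity.

Items (1) and (2) follow by taking $F$ to be $\sin u(f)$, $\sinh u(f)$ and $u(f)$. For (3), take $\nu_1=\nu_2$ and apply the Cauchy--Schwarz inequality for $\mathcal K$ to $e^{2u(f)}$ and $1$. This gives $\av{e^{2\phi(f)}}\ge\av{e^{\phi(f)}}^4$. Iterating with $2^{-k}f$ and letting $k\to\infty$ proves (3).
\end{proof}

We call the last bound in (2) \emph{Gaussian domination}. We also need a comparison for angles, in the spirit of \cite{MMP}. Write $[x]$ for the representative of $x$ modulo $2\pi$ in $(-\pi,\pi]$.

\begin{lemma}\label{le:angle}
Let $\nu_1\succeq\nu_2$, and let $Y_i=\phi(f_i)$, $1\le i\le n$, be defined modulo $2\pi$ in both models. Let $\xi_i$ be independent $N(0,\tau^2)$ variables, and let $p_a$ be the density of $(Y_i+\xi_i)_i$ modulo $2\pi$ under $\nu_a$. Then
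\begin{equation}\label{eq:dens}
p_1(\theta)/p_1(0)\le p_2(\theta)/p_2(0).
\end{equation}
Moreover, for $\lambda>0$,
\begin{equation}\label{eq:angle}
\av{e^{\lambda\sum|[Y_i]|}}_1\le(4e)^n\,e^{\frac{\lambda^2}2\sum\av{[Y_i]^2}_2}\,\av{e^{\lambda\sum|[Y_i]|}}_2.
\end{equation}
\end{lemma}

\begin{proof}
By Fourier expansion, $p_1(0)p_2(\theta)-p_1(\theta)p_2(0)$ is a positive multiple of
\[
\sum_{a,b}\chi_1((a+b)\cdot f)\,\chi_2((a-b)\cdot f)\,e^{-\tau^2(|a|^2+|b|^2)}\sin(a\cdot\theta)\sin(b\cdot\theta),
\]
where $a,b\in\frac12\Z^n$ lie in the same coset of $\Z^n$. Each coset contributes a nonnegative amount by \eqref{eq:kernel}. This proves \eqref{eq:dens}.

The wrapped Gaussian density $g$ satisfies $g(0)e^{-[y]^2/2\tau^2}\le g(y)\le g(0)$. Jensen's inequality therefore gives $p_1(0)/p_2(0)\le\exp(\sum\av{[Y_i]^2}_2/2\tau^2)$. Take $\tau=1/\lambda$ and integrate \eqref{eq:dens} against $e^{\lambda\sum|[\theta_i]|}$. Removing the noise costs at most $(\E e^{\lambda|\xi_1|})^n\le(2\sqrt e)^n$ on each side.
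\end{proof}

\subsection{Local bounds}
The next bounds are uniform in the volume. They concern points at distance at least two from the boundary of a flat model, or arbitrary points of $L\Sigma$ for large $L$.

\begin{lemma}\label{le:loc}
Suppose $\mu,s,|h|\le M$. With $C$ depending only on $\beta$ and $M$,
\begin{gather}
0\le\av{\wick{\cos(\phi(x)+\phi(f))}}\le C\quad\text{if }|f|\le1,\qquad \av{e^{U_1(h)}}\le e^{C\|h\|_1},\label{eq:loc1}\\
|\av{\wick{\cos\phi(x)}\,\phi(f)^2}|\le C\big(\|f\|_\infty^2+(f,\sC f)\big).\label{eq:loc2}
\end{gather}
The pointwise bounds also hold with the cosine at $x$ regularized, uniformly in $\eps$.
\end{lemma}

\begin{proof}
For the first bound, use Lemma \ref{le:gin} to pass to a Dirichlet square of side two centered at $x$. Then apply Lemma \ref{le:ons} with one point fixed, together with $Z\ge1$. For the second, the Coulomb expansion allows us to replace $h$ by $|h|$, and
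\[
\log\av{e^{U_1(|h|)}}=\int_0^1\av{U_1(|h|)}_{\mu+t|h|}\,dt\le C\|h\|_1.
\]
For \eqref{eq:loc2}, let $\Lambda(t)=e^{t^2(f,\sC f)/2}\av{\wick{\cos(\phi(x)+t\phi(f))}}$. By the Coulomb expansion, $\Lambda$ is the Laplace transform of a positive measure. Hence $0\le\Lambda''(0)\le t^{-2}(\Lambda(t)+\Lambda(-t))$. The expectation in \eqref{eq:loc2} equals $(f,\sC f)\Lambda(0)-\Lambda''(0)$, and we take $t^{-2}=\|f\|_\infty^2+(f,\sC f)$.
\end{proof}

Let $S_r=[-r,r]^2$. An \emph{$r$-model} is a model with $\mu,s\le2$ on a square contained in $S_r$, which is either Dirichlet, or Neumann with $s\ge r^{-2}$ on some unit square. By the Poincar\'e inequality, $\sC\le r^C$ as an operator on $L^2$.

\begin{lemma}\label{le:approx}
In an $r$-model, let $h$ satisfy $|h|\le1$ and be supported in a square of side two at distance at least ten from the boundary. Put
\[
U_1^\eps=\int h\,\eps^{-\alpha}\cos\phi_\eps,\qquad U_2^\eps=\int h\,\big(\min(\phi_\eps^2,\eps^{-2})+2\alpha\log\eps\big).
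\]
Then $\|U_i(h)\|_p\le C_pr^C$ for $p<\infty$, and $\|U_i(h)-U_i^\eps\|_2\le Cr^C\eps^c$.
\end{lemma}

\begin{proof}
Set $\mu=0$ on the concentric square $S$ of side eight. The original model has density at most $e^{U_1(\mu1_S)}$ with respect to the new one, and this has bounded moments by \eqref{eq:loc1}. By H\"older's inequality and interpolation, it suffices to prove two things in the new model: the stated $L^2$ rate, and the $L^p$ bounds for $U_i^\eps$ uniformly in $\eps$.

In the new model, $\phi=\phi^0+H$ on $S$. Here $\phi^0$ is the Gaussian Dirichlet field on $S$, and $H$ is an independent solution of $(-\Delta+s)H=0$. By Gaussian domination and interior elliptic estimates, the $C^1$ norm of $H$ near the support of $h$ has $L^p$ norm at most $C_pr^C$.

Condition on $H$. The moment bounds follow from Lemma \ref{le:ons} for $i=1$ and from Gaussian hypercontractivity for $i=2$. The covariance of $\phi^0$ is $-2\alpha\log|x-y|$ plus a locally H\"older function. Circle averaging leaves the logarithm unchanged when $|x-y|>2\eps$. The region $|x-y|\le2\eps$ contributes $O(\eps^{2-2\alpha})$ to the second moments, up to factors polynomial in $H$. This gives the $L^2$ rate. Finally, the truncation in $U_2^\eps$ changes the integrand by at most $\eps^2\phi_\eps^4$.
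\end{proof}

\section{Screening estimates for box averages}\label{sec:screen}

In this section we show that the average of $\phi$ over a box of side $\ell$ lies within distance of order $1/\ell$ of $2\pi\Z$. The exact exponent will be needed in Section \ref{sec:mix}.

We write $X_B$ for the average of $\phi$ over $B$, and $\phi(T)=\phi(1_T)$. An $\ell$-box is a square of the grid $\ell\Z^2$. A \emph{free} rectangle is a Neumann model with $s=0$ and $\mu=\frac12$. We use the norm $\|Y\|=\inf\{a>0:\av{e^{|Y|/a}}\le2\}$. Let $a(\ell)$ be the larger of the following two numbers:
\begin{itemize}
\item the norm of $[X_B]$ in a free $\ell$-box $B$;
\item the norm of $X_B-X_{B'}$ in a free domino consisting of two adjacent $\ell$-boxes $B,B'$.
\end{itemize}

\subsection{A qualitative estimate}

\begin{lemma}\label{le:soft}
We have $a(\ell)\to0$ as $\ell\to\infty$.
\end{lemma}

\begin{proof}
By scaling, we may keep the Neumann rectangles fixed and let the constant fugacity $\mu$ tend to infinity. Both variables are uniformly sub-Gaussian, so convergence in probability is enough.

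\step{Step 1: A Gaussian limit}
For a rectangle $R$, let $J_R=\int_R\partial_1\phi$. Let $Q$ be the unit square, and let $\varsigma$ be the decreasing limit of $\av{J_Q^2}_{Q,\mu}$. Take $R=[0,m]\times[0,1]$ with an integer $m\ge2$. Cutting $R$ into squares of side $1/n$ gives
\[
\log\av{e^{tJ_R}}_{R,\mu}\le mn^2\log\av{e^{tJ_Q/n}}_{Q,\mu n^{\alpha-2}}\le\frac{mt^2}2\av{J_Q^2}_{Q,\mu n^{\alpha-2}}+\frac{Cmt^4}{n^2}
\]
for $n\ge|t|$. Letting $\mu\to\infty$ and then $n\to\infty$, the upper limit of the left side is at most $m\varsigma t^2/2$.

On the other hand, cutting $Q$ into $m$ copies of $m^{-1}R$ gives $\varsigma\le m^{-1}\lim_\mu\av{J_R^2}_{R,\mu}$. By Lemma \ref{le:gin}(3), the lower limit is at least $m\varsigma t^2/2$. Thus $J_R$ converges in law to $N(0,m\varsigma)$.

\step{Step 2: The limiting variance vanishes}
The variable $J_R$ is the difference of the averages of $\phi$ over the two short sides of $R$. Let $Y$ be the average over one side of $Q$. Cutting $R$ into unit squares gives, for $\mu\ge1$,
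\[
\av{\cos J_R}_{R,\mu}\ge\av{\cos Y}_{Q,\mu}^2\ge\av{\cos Y}_{Q,1}^2>0.
\]
Strict positivity comes from the first order term of the Coulomb expansion. Hence $e^{-m\varsigma/2}$ is bounded below uniformly in $m$, and $\varsigma=0$.

By cutting into squares, it follows that $\int V\cdot\nabla\phi\to0$ in $L^2$ for every vector field $V$ that is constant on the squares of a fixed grid. Gaussian domination extends this to $V\in L^2$. In particular, differences of box averages tend to zero, both in the square and in the domino.

\step{Step 3: The constant mode}
The numbers $\av{\cos kX_Q}_{Q,\mu}$ increase with $\mu$. Thus $X_Q$ modulo $2\pi$ converges to a law $\varpi$ with nonnegative Fourier coefficients, the first of which is positive.

Divide $Q$ into $n$ equal squares. By Step 2, their averages converge jointly to $(\Theta,\dots,\Theta)$ with $\Theta\sim\varpi$. If we cut the squares apart, the limit is instead $\varpi^{\otimes n}$. With $g$ the wrapped standard Gaussian density, \eqref{eq:dens} gives
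\[
\int g(\theta-t)^n\,\varpi(dt)\le g(0)^n\Big(\frac{g*\varpi(\theta)}{g*\varpi(0)}\Big)^n.
\]
If $\theta$ is in the support of $\varpi$, the $n$th root of the left side tends to $g(0)$. Hence $g*\varpi(\theta)\ge g*\varpi(0)$, and the signs of the Fourier coefficients force $\cos\theta=1$. Thus $\varpi=\delta_0$.
\end{proof}

\subsection{Quantitative estimates}

\begin{proposition}\label{pr:screen}
For large $\ell$ we have $a(\ell)\le C\ell^{-3/4}$. If $\ell$ is also a power of two, then in a free $\ell$-box
\begin{equation}\label{eq:laplace}
\av{[X_B]^2}\le C\ell^{-2},\qquad\av{e^{\lambda[X_B]}}\le e^{C\lambda^2\ell^{-2}}\quad\text{for }|\lambda|\le\ell^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
Consider a free $N\ell$-box, or a free domino of two such boxes, and divide it into $\ell$-boxes. Write $a=a(\ell)$ and
\[
\mathcal S=\sum_B|[X_B]|+\sum_{B\sim B'}|X_B-X_{B'}|.
\]
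Split the adjacent pairs into four matchings. For each matching, cut into the corresponding dominoes and use Lemma \ref{le:gin}(2) with $e^{|x|}\le e^x+e^{-x}$. For the first sum, cut into boxes and use \eqref{eq:angle}. H\"older's inequality then gives $\av{e^{\mathcal S/5a}}\le C^{N^2}$. If $a$ is small enough in terms of $N$, it follows that
\[
\|\mathcal S1_{\mathcal S\ge1}\|\le10a.
\]

Let $Y=\sum\pm X_B$, with all signs positive for the square and with opposite signs on the two halves of the domino. The variable entering $a(N\ell)$ is $Y'=[Y/N^2]$ in the first case and $Y'=Y/N^2$ in the second. If $\mathcal S<1$, all the $X_B$ are closest to the same multiple of $2\pi$, and $Y'=[Y]/N^2$. In general, the discrete $L^1$ Poincar\'e inequality gives $|Y'|\le C\mathcal S/N$. Thus
\[
|Y'|\le N^{-2}|[Y]|+CN^{-1}\mathcal S1_{\mathcal S\ge1}.
\]
After cutting into boxes, the $[X_B]$ are independent and symmetric with norm at most $a$. Hence \eqref{eq:angle}, with $n=1$ and $\lambda=c/(Na)$, gives $\|[Y]\|\le CNa$. We conclude that $a(N\ell)\le C_0a(\ell)/N$ with an absolute constant $C_0$. Choose $N\ge C_0^4$ and iterate, starting from Lemma \ref{le:soft}. This proves the first claim.

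Let $v(\ell)=\av{[X_B]^2}$ in a free $\ell$-box. Cutting a free $2\ell$-box $Q$ into four gives
\[
\av{\cos4X_Q}\ge(1-v(\ell)/2)^4\ge1-2v(\ell).
\]
Since $\cos4x\le1-8[x]^2+C[x]^4$, we get $8v(2\ell)\le2v(\ell)+C\ell^{-3}$. Thus $\ell^2v(\ell)$ is bounded along powers of two. Finally, by symmetry, $\av{e^{\lambda[X_B]}}\le1+\lambda^2v(\ell)/2+C\lambda^4\ell^{-3}$ in the stated range.
\end{proof}

\begin{corollary}\label{co:tail}
Let $\ell$ be a large power of two. Suppose that $\mu\ge\frac12$ on a square $S$ of side at most $2r$ which is a union of $\ell$-boxes, in a flat model or in a chart. For $k\in\Z$, let $\mathcal G_k$ be the event that $|X_B-2\pi k|\le\ell^{-1/2}$ for all $\ell$-boxes $B\subset S$.
\begin{enumerate}
\item The event $\bigcup_k\mathcal G_k$ has probability at least $1-Cr^2e^{-c\ell^{1/4}}$.
\item Let $T\subset S$ be a union of $\ell$-boxes, and suppose that
\begin{equation}\label{eq:adm}
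|T|\le\sA,\qquad0<t\le\min(\ell^2,\sA\ell^{-3/2}).
\end{equation}
Then $\mathcal G_0\cap\{\phi(T)\ge t\}$ has probability at most $C\sA e^{-c_1t^2/\sA}$, where $c_1>0$ depends only on $\beta$.
\end{enumerate}
\end{corollary}

\begin{proof}
The model is stiffer than any disjoint collection of free boxes and dominoes in $S$. By \eqref{eq:angle} and Lemma \ref{le:gin}(2), all the $[X_B]$ and all differences between neighboring boxes have norm at most $C\ell^{-3/4}$. A union bound gives (1).

For (2), order the boxes of $T$ and let $Y$ be a partial sum of the $X_B$. By \eqref{eq:angle} and \eqref{eq:laplace}, $\av{e^{\lambda|[Y]|}}\le Ce^{C\lambda^2\sA\ell^{-4}}$ for $0<\lambda\le\ell^{1/2}$. Taking $\lambda=ct\ell^2/\sA$, we see that $|[Y]|\ge t/\ell^2$ has probability at most $Ce^{-c_1t^2/\sA}$. On the event in (2), some partial sum lies in $[t/\ell^2,t/\ell^2+\ell^{-1/2}]\subset[0,\pi]$. We conclude by a union bound over partial sums.
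\end{proof}

\section{Decay of correlations and dependence on boundary conditions}\label{sec:mix}

We now turn the Gaussian tail bound of Corollary \ref{co:tail} into decay of correlations. The idea is that long range correlations require a long sign cluster, and a long cluster makes $\phi(T)$ too large for a suitable set $T$.

\subsection{Statements of the estimates}
Fix $\kappa\in(0,1)$. We call a quantity \emph{negligible} if it is $O(e^{-r^c})$ as $r\to\infty$, with constants depending only on $\beta$ and $\kappa$.

\begin{proposition}\label{pr:two}
Let $R\ge r^\kappa$ be an integer, and consider an $r$-model on a square containing $S_{4R}$. Assume one of the following:
\begin{enumerate}
\item[(a)] $s\ge\frac12$ on $S_{2R}$;
\item[(b)] for some $r'\ge4R$ the domain contains $S_{r'}$, $\mu\ge\frac12$ on $S_{r'}$, and $s\ge(r')^{\kappa-2}$ on $S_{r'}\setminus S_{r'/2}$.
\end{enumerate}
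Let $B=S_2$, and let $B'$ be a square of side four in the domain, disjoint from $S_R$. Then $\av{\phi(B)\phi(B')}$ is negligible.
\end{proposition}

We write $N_r(\mu,s)$ and $D_r(\mu,s)$ for the Neumann and Dirichlet models on $S_r$.

\begin{proposition}\label{pr:local}
Let $r^\kappa\le\rho\le r$ and $0\le\mu,s\le2$. Assume either that $s\ge\frac12$ on $S_r$, or that $\mu\ge\frac12$ on $S_r$ and $s\ge r^{\kappa-2}$ on $S_r\setminus S_{r/2}$. Let $U=U_i(h)$, where $i\in\{1,2\}$, $|h|\le1$, and $h$ is supported in $S_1$. Then for every model $\nu$ with
\[
N_r(\mu,s)\preceq\nu\preceq D_\rho(\mu,s),
\]
the difference $\av{U}_\nu-\av{U}_{D_\rho(\mu,s)}$ is negligible.
\end{proposition}

We record a consequence. Suppose $0\le\mu,s\le2$ on $\R^2$, and either $\mu\ge\frac12$ everywhere or $s\ge\frac12$ everywhere. Then
\begin{equation}\label{eq:DD}
|\av{U}_{D_{\rho'}(\mu,s)}-\av{U}_{D_\rho(\mu,s)}|\le Ce^{-\rho^c}\qquad\text{for all }\rho'\ge\rho.
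\end{equation}
For $\rho'\le2\rho$, this is Proposition \ref{pr:local} with $r=4\rho$ and with $(\mu,s)$ replaced by $(1,1)$ outside $S_{2\rho}$. The general case follows by summing over dyadic scales.

\subsection{Tools for the analysis of sign clusters}
From now on, $w=R^{9/10}$, and $\ell$ is a power of two with $R^{4/7}\le\ell<2R^{4/7}$.

\subsubsection{Detecting a long path}
A long path is either nearly straight at some scale, so that it can be covered by thin rectangles, or it is very long compared with a coarse approximation. In both cases it is easy to detect. Related uses of tortuosity appear in \cite{AB,AHP}.

\begin{lemma}\label{le:geom}
Fix $\eta,c_1>0$. For large $R$ there is a finite family $\mathcal F$ of triples $(T,\sA,t)$ with the following properties.
\begin{enumerate}
\item Each $T\subset S_{2R}$ is a union of $\ell$-boxes, \eqref{eq:adm} holds, and $\sA\le CR^2$.
\item We have $\sum_{\mathcal F}e^{-c_1t^2/\sA}\le e^{-cR^{1/10}}$.
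\item Let $\omega$ be a lattice path of mesh at most one from $S_2$ to $\partial S_R$. Let $\sm$ be a measure with $\sm(B(x,w/2))\ge\eta w$ for all $x\in\omega\cap S_R$. Then $\sm(T)\ge t$ for some $(T,\sA,t)\in\mathcal F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M,J$ be large integers, to be chosen in terms of $\eta$ and $c_1$, and put $w_j=M^jw$.

\step{Step 1: Coarse graining}
Stop $\omega$ when it reaches $\partial S_R$. Among all chains of points of $\omega$ that join its endpoints with steps of length at most $w$, let $\Gamma_0$ have the fewest steps. Nonconsecutive points of $\Gamma_0$ are more than $w$ apart. Hence $\Gamma_0$ has at most $C(R/w)^2$ points, and the open discs of radius $w/2$ around them cover no point more than twice.

We obtain $\Gamma_j$ from $\Gamma_{j-1}$ as follows. From the current point, move to the last point of $\Gamma_{j-1}$ before the chain first leaves the closed disc of radius $w_j$ around the current point. Stop if it never leaves.

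Each step of $\Gamma_j$ consists of at least $M$ steps of $\Gamma_{j-1}$, and its length is between $w_j-w_{j-1}$ and $w_j$. Call the step \emph{straight} if it consists of exactly $M$ steps. Let $n_j$ be the number of steps of $\Gamma_j$. Every point of $\Gamma_0$ is within $2w_j$ of the latest preceding point of $\Gamma_j$. In particular, for $j\le J$,
\begin{equation}\label{eq:nrange}
R/(2w_J)\le n_j\le C(R/w)^2.
\end{equation}
Any $k$ steps of $\Gamma_j$ account for at least $kM^j$ points of $\Gamma_0$. The union of the corresponding discs has $\sm$-measure at least $\eta kw_j/2$.

\step{Step 2: Many straight steps}
Suppose that for some $1\le j\le J$, at least half of the $n=n_j$ steps of $\Gamma_j$ are straight. The intermediate points of a straight step lie in an ellipse with major axis $Mw_{j-1}$ and distance between foci at least $(M-1)w_{j-1}$. They are therefore within $\sqrt Mw_{j-1}$ of the segment joining the endpoints.

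Round the points of $\Gamma_j$ to the grid $w_{j-1}\Z^2$. Let $T$ be the union of the $\ell$-boxes within distance $10\sqrt Mw_{j-1}$ of the rounded straight segments. Then
\[
\sm(T)\ge t:=\eta nw_j/4,\qquad|T|\le\sA:=Cnw_j^2/\sqrt M,\qquad t^2/\sA\ge c\eta^2\sqrt M\,n.
\]
For given $j$ and $n$ there are at most $(CM^2)^n$ possible sets $T$. The constants here are absolute, so we can fix $M$ such that these triples contribute at most $e^{-n}$ to the sum in (2).

\step{Step 3: Few straight steps}
Otherwise, $n_{j-1}\ge(M+\frac12)n_j$ for all $1\le j\le J$. Put $n=n_J$ and round $\Gamma_J$ to $w_J\Z^2$. Let $T$ be the union of the $\ell$-boxes within distance $5w_J$ of the rounded points. Then
\[
\sm(T)\ge t:=\tfrac\eta2\big(1+\tfrac1{2M}\big)^Jnw_J,\qquad|T|\le\sA:=Cnw_J^2.
\]
There are at most $C^n$ possible sets, with $C$ absolute. We can fix $J$ such that they contribute at most $e^{-n}$.

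Let $\mathcal F$ consist of all these triples with $n$ in the range \eqref{eq:nrange}. Then (2) and (3) hold. For (1), note that $t\le CR^{11/10}\ll\ell^2$ and $t/\sA\le CR^{-9/10}\ll\ell^{-3/2}$.
\end{proof}

\subsubsection{The metric graph}
Extend the lattice Gaussian field to the edges by independent Brownian bridges. A \emph{cluster} is a connected component of $\{\phi\ne0\}$. The \emph{mass} of a cluster $\mathcal C$ is the measure $\sm_{\mathcal C}$ that gives weight $\delta^2|\phi_x|$ to each vertex $x\in\mathcal C$. We use the following known facts, valid on any finite network with killing.
\begin{itemize}
\item Given $|\phi|$, the signs of the clusters are independent and uniform \cite{Lupu}.
\item The field $\phi^2/2$ has the law of the occupation field $\mathcal L$ of the Poisson loop soup of intensity $\frac12$ on the metric graph. The loops contained in a subdomain give the Dirichlet field of that subdomain in the same way \cite{LeJan,Lupu}.
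\item For vertices $x,y$ there is a finite measure $P_{xy}$ on paths $\omega$ from $x$ to $y$ such that
\[
\E[\phi_x\phi_yF(\phi^2/2)]=\int\E[F(\mathcal L+\mathcal L_\omega)]\,P_{xy}(d\omega),
\]
where $\mathcal L_\omega$ is the local time of $\omega$ \cite{BFS,Dyn}, \cite[Chapter 8]{MR}. The vertices visited by $\omega$ are connected within $\{\mathcal L_\omega>0\}$.
\end{itemize}
The interaction depends only on $|\phi|$, so the first fact also holds in the interacting lattice model.

\begin{lemma}\label{le:pz}
Let $b$ be a square of side $\theta\le1$, let $\delta\le\theta/100$, and let $\phi$ be the Gaussian Dirichlet field in $b$ with $s\le2$. Let $\omega$ be a deterministic set of vertices containing a path from the middle third of $b$ to $\partial b$. With probability at least $c$, the clusters meeting $\omega$ have total mass at least $c\theta^2$. The constant depends only on $\beta$.
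\end{lemma}

\begin{proof}
Let $W$ be the conditional expectation of $\phi(b)$ given $|\phi|$ and $\phi|_\omega$. It is the signed sum of the masses of the clusters meeting $\omega$. Choose one vertex of $\omega$ on each concentric lattice square of side between $\theta/2$ and $2\theta/3$, and let $\pi$ be the uniform probability measure on these vertices.

The covariance is at most $C\log(C\theta/(\delta+|x-y|))$, so $\E\phi(\pi)^2\le C$. Also $\E[W\phi(\pi)]=\E[\phi(b)\phi(\pi)]\ge c\theta^2$. Hence $\E W^2\ge c\theta^4$, while $\E W^4\le\E\phi(b)^4\le C\theta^8$. The Paley--Zygmund inequality concludes the proof.
\end{proof}

\subsection{Proofs of the estimates}

\begin{proof}[Proof of Proposition \ref{pr:two}]
We work on the lattice with $\delta$ small. For a given model we need only finitely many continuum estimates, and these carry over to small $\delta$ at the cost of a constant.

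Put $\psi=\sqrt{2(\mathcal L+\mathcal L_\omega)}$. Let $\Q$ be the product of $\delta^4\sum_{x\in B,y\in B'}P_{xy}$ and the law of the loop soup, weighted by $Z^{-1}e^{U_1(\mu)}$ evaluated at $\psi$. This is a positive measure, and
\begin{equation}\label{eq:Q}
\Q[F(\psi)]=\av{\phi(B)\phi(B')F(|\phi|)}\le r^C\av{F(|\phi|)^2}^{1/2}
\end{equation}
by Gaussian domination. We must bound the total mass of $\Q$. Let $\mathcal C$ be the cluster of $\psi$ containing the vertices of $\omega$.

\step{Step 1: The cluster of the path has large mass}
We claim that for some $\eta>0$ depending only on $\beta$, outside a set of negligible $\Q$-measure,
\begin{equation}\label{eq:fat}
\sm_{\mathcal C}(B(x,w/2))\ge\eta w\qquad\text{for all vertices }x\in\omega\cap S_R.
\end{equation}
Let $n=\lfloor w/10\rfloor$. For each such $x$ there is a chain of $n$ distinct unit boxes, starting with one containing $x$, such that consecutive boxes touch and all of them meet $\omega$. There are at most $CR^28^n$ possible chains. Fix one, and let $T$ be the union of the concentric squares of side three. Then $T\subset B(x,w/2)$. Let $\mathcal T$ be the event that $\omega$ meets every box of the chain and $\sm_{\mathcal C}(T)<\eta w$.

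Define $\Q'$ in the same way as $\Q$, but with $\mu$ set to zero on $T$. Fix a small $\theta$. If $\omega$ meets every box of the chain, we can select, as a function of $\omega$, at least $cn/\theta$ disjoint squares $b\subset T$ of side $\theta$ whose middle thirds meet $\omega$. The weight defining $\Q'$ does not involve the loops inside these squares. Given $\omega$, these loops therefore form independent loop soups with their original laws.

Adding further loops only increases $\psi$ and enlarges clusters. Lemma \ref{le:pz} and the binomial tail bound thus give $\Q'(\mathcal T)\le\Q'[1]e^{-cn/\theta}$, provided $\eta$ is a small multiple of $\theta$.

Since $Z$ increases with $\mu$, we have $\Q\le e^{U_1(\mu1_T)}\Q'$. Apply the Cauchy--Schwarz inequality, then \eqref{eq:Q} for $\Q'$, and finally \eqref{eq:loc1}. We obtain
\[
\Q(\mathcal T)\le\Q'[e^{2U_1(\mu1_T)}]^{1/2}\,\Q'(\mathcal T)^{1/2}\le r^Ce^{Cn-cn/\theta},
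\]
with $C,c$ independent of $\theta$. For small $\theta$, the sum over chains is negligible. This proves \eqref{eq:fat}.

\step{Step 2: Clusters of large mass are rare}
Let $\mathcal F$ be given by Lemma \ref{le:geom}, with $c_1\le1/(4\beta)$ as in Corollary \ref{co:tail}. Let $\mathcal H$ be the event that some cluster has mass at least $t$ in $T$, for some $(T,\sA,t)\in\mathcal F$. This event depends only on the absolute value of the field, and it holds for $\psi$ whenever \eqref{eq:fat} does. By \eqref{eq:Q}, it remains to show that $\av{1_{\mathcal H}}$ is negligible.

Condition on $|\phi|\in\mathcal H$ and select such a cluster and triple. With probability at least $\frac14$, this cluster is positive and the other clusters together contribute a nonnegative amount to $\phi(T)$. Hence $\av{1_{\mathcal H}}$ is at most four times the probability of
\[
\mathcal B=\{\phi(T)\ge t\text{ for some }(T,\sA,t)\in\mathcal F\}.
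\]
This is a closed event involving finitely many averages, so it suffices to bound its probability in the continuum.

In case (a), we have $(1_T,\sC1_T)\le2\beta|T|$. Gaussian domination and Lemma \ref{le:geom}(2) show that $\mathcal B$ has negligible probability.

In case (b), apply Corollary \ref{co:tail} to the $\ell$-boxes contained in $S_{r'}$. Consider the average of $\phi$ over those boxes that lie outside $S_{r'/2}$. By Gaussian domination, it is sub-Gaussian with variance at most $C(r')^{-\kappa}$. Hence $\bigcup_{k\ne0}\mathcal G_k$ has negligible probability, and so does $\mathcal G_0^c$. Finally, $\mathcal B\cap\mathcal G_0$ has negligible probability by Corollary \ref{co:tail}(2) and Lemma \ref{le:geom}(2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:local}]
By linearity we may take $h\ge0$. Then $\av U$ is monotone in the stiffness, and it suffices to treat $\nu=N_r(\mu,s)$. Put $R=\lfloor\rho/20\rfloor$. We apply Proposition \ref{pr:two} with $\kappa/2$ in place of $\kappa$.

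\step{Step 1: Covariances of local observables}
The lattice models are ferromagnetic, so they satisfy the FKG inequality. It follows, as in \cite{New}, that
\[
|\mathrm{Cov}(F,F')|\le\av{\phi(f)\phi(f')}
\]
whenever $\phi(f)\pm F$ and $\phi(f')\pm F'$ are increasing in $\phi$. This passes to Lipschitz functions of finitely many smooth averages of the continuum field, and then by approximation to the observables $U_i^\eps$.

Let $U'=U_j(h')$, with $|h'|\le1$ supported in a unit box of $S_{10R}\setminus S_{2R}$. The functional derivatives of the regularized observables are bounded by $2\eps^{-1}1_B$ and $2\eps^{-1}1_{B'}$, where $B'$ is the concentric square of side four. By Lemma \ref{le:approx},
\[
|\mathrm{Cov}(U,U')|\le4\eps^{-2}\av{\phi(B)\phi(B')}+Cr^C\eps^c.
\]
Optimizing in $\eps$, this covariance is negligible in every model covered by Proposition \ref{pr:two}.

\step{Step 2: Creating a massive Gaussian collar}
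Let $\tilde s=2$ on $S_{10R}\setminus S_{2R}$ and $\tilde\mu=0$ on $S_{10R}\setminus S_{4R}$, and let $\tilde s=s$ and $\tilde\mu=\mu$ elsewhere. Write $\approx$ between two models if their expectations of $U$ differ negligibly. Then
\begin{align*}
N_r(\mu,s)&\approx N_r(\mu,\tilde s)\approx N_r(\tilde\mu,\tilde s)\succeq N_{10R}(\tilde\mu,\tilde s),\\
N_r(\mu,s)&\preceq D_\rho(\mu,s)\preceq D_\rho(\mu,\tilde s)\approx D_\rho(\tilde\mu,\tilde s)\preceq D_{10R}(\tilde\mu,\tilde s).
\end{align*}
Indeed, along each linear interpolation, the derivative of $\av U$ is a sum of $O(R^2)$ covariances as in Step 1. If $s\ge\frac12$, hypothesis (a) of Proposition \ref{pr:two} holds throughout. Otherwise (b) holds with $r'=r$ while the mass is raised, and with $r'=4R$ while the fugacity is lowered.

\step{Step 3: Comparing the last two models}
Let $H$ be the difference between the Neumann and Dirichlet covariances on $S_{10R}$ with squared mass $\tilde s$. It is a positive semidefinite kernel. By the Feynman--Kac formula, $|H|\le e^{-cR}$ on $S_{4R}\times S_{4R}$, since a path contributing to $H$ must cross the collar. In the Coulomb expansion, the Neumann weight of $n$ charges is therefore the Dirichlet weight times a factor in $[1-n^2e^{-cR},1]$.

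Inserting $U_1(h)$ adds one charge. Inserting $U_2(h)$ multiplies the weight by
\[
\int h(x)\Big(\E\,\wick{\phi(x)^2}-\big(\textstyle\sum_jq_j\sC(x,x_j)\big)^2\Big)dx.
\]
This factor is at most $r^C(1+n)^2$ in absolute value, and it differs between the two models by at most $r^C(1+n)^2e^{-cR}$.

By \eqref{eq:loc1}, replacing $\tilde\mu$ by $e^{1/R^2}\tilde\mu+h$ multiplies $Z$ by at most a constant. Thus, with or without the additional charge, the sum of the weights times $(1+n)^4$ is at most $r^CZ$. The two expectations of $U$ consequently differ by at most $r^Ce^{-cR}$.
\end{proof}

\section{The free energy on a closed surface -- Proof of Theorem \ref{th:main}}\label{sec:main}

In this section $M=L\Sigma$, and constants may depend on $\Sigma$. Write $\phi=\bar\phi+\phi^\circ$, where $\bar\phi$ is constant and $\phi^\circ$ has mean zero. With $\E$ denoting expectation over the field $\phi^\circ$ of covariance $\beta G$, define for constants $\mu\ge0$ and $s>0$
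\[
\mathcal Z(\mu,s)=\frac1{2\pi}\int_\R\E\exp\Big(\mu U_1(1)-\frac s{2\beta}U_2(1)\Big)\,d\bar\phi.
\]
The corresponding probability measure is the model $(\mu,s)$ on $M$, and
\begin{equation}\label{eq:derivs}
\partial_\mu\log\mathcal Z=\av{U_1(1)},\qquad\partial_s\log\mathcal Z=-\tfrac1{2\beta}\av{U_2(1)}.
\end{equation}
We fix a sufficiently small $\kappa\in(0,\frac1{240}]$ and put
\[
s_0=L^{2\kappa-2},\qquad\mathcal P=\big([\tfrac34,\tfrac32]\times[0,1]\big)\cup\big([0,1]\times\{1\}\big).
\]
The theorem will follow from the next three statements.

\begin{lemma}\label{le:gauss}
There is an absolute constant $c_2$ such that
\[
\log\mathcal Z(0,1)=\frac12\log\frac{\beta\,{\det}'(-\Delta_M)}{2\pi|M|}+c_2|M|+O(L^{-2}).
\]
\end{lemma}

\begin{proposition}\label{pr:curv}
There are continuous functions $a_i,b_i$ on $\mathcal P$, independent of $\Sigma$ and $L$, such that for $i=1,2$
\[
\av{U_i(1)}_{\mu,s}=a_i(\mu,s)|M|+2\pi\chi\,b_i(\mu,s)+O(L^{-1/2}),
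\]
uniformly over $(\mu,s)\in\mathcal P$ with $s\ge s_0$.
\end{proposition}

\begin{proposition}\label{pr:small}
Uniformly in $\mu\in[\frac78,\frac54]$,
\[
\log\Xi_M(\mu)=\log\mathcal Z(\mu,s_0)+\frac{s_0}{2\beta}a_2(\mu,s_0)|M|+O(L^{-1/120}).
\]
\end{proposition}

Lemma \ref{le:gauss} is a Gaussian computation, given in Appendix \ref{app:gauss}.

\subsection{Expansion in the curvature}

\begin{proof}[Proof of Proposition \ref{pr:curv}]
\step{Step 1: Local coordinates}
Around each $x\in M$ there is an isothermal chart $S_r$, with $r=cL$, in which $0.9\le e^{2\sigma}\le1.1$ and
\[
\sigma(y)=-\tfrac14K(x)|y|^2+O(|y|^3L^{-3}).
\]
Here $K=O(L^{-2})$ is the Gauss curvature. The harmonic part of the two-jet of $\sigma$ has been removed by a holomorphic change of coordinates.

Fix a smooth radial function $h\ge0$ on $\R^2$ with integral one and support in $B(0,\frac12)$. Put
\[
h_x(z)=\frac{h(d(x,z))}{\int_Mh(d(x',z))\,dx'}.
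\]
Then $U_i(1)=\int_MU_i(h_x)\,dx$. In the chart at $x$, the measure $h_x(z)\,dz$ has density $h+K(x)h_1+O(L^{-3})$, where the bounded function $h_1$ depends only on $h$. We have $\int h_1=0$, because $h_x$ has integral one on a round sphere.

\step{Step 2: The coefficients}
For large $\rho$ and $|K|\le\rho^{-3}$, let $\sigma_K=-\frac14K|y|^21_{S_\rho}$. In the notation \eqref{eq:conf}, define
\begin{equation}\label{eq:Phi}
\Phi_{i,\rho}(K)=\Big\langle\int(h+Kh_1)\,O_i^{\sigma_K}\Big\rangle_{D_{2\rho}(\mu e^{(2-\alpha)\sigma_K},\,se^{2\sigma_K})}.
\end{equation}
Consider derivatives of such an expectation with respect to bounded changes of the parameters inside $S_\rho$. They are cumulants of sums of $O(\rho^2)$ local observables. By Lemma \ref{le:approx}, the first two derivatives are $O(\rho^C)$, with an exponent independent of $\kappa$. In particular, $|\Phi_{i,\rho}''|\le\rho^C$.

By \eqref{eq:DD}, $|\Phi_{i,\rho}-\Phi_{i,\rho'}|\le Ce^{-\rho^c}$ on their common domain when $\rho\le\rho'\le2\rho$. Interpolating with the second derivative bound gives an estimate of the same form for the first derivatives at zero. Hence the limits
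\[
a_i=\lim_{\rho\to\infty}\Phi_{i,\rho}(0),\qquad b_i=\lim_{\rho\to\infty}\Phi_{i,\rho}'(0)
\]
exist with error $O(e^{-\rho^c})$, uniformly on $\mathcal P$. They are continuous as uniform limits of continuous functions. Varying $\mu$ only inside $S_\rho$ and using \eqref{eq:DD}, we also get
\begin{equation}\label{eq:lip}
|a_2(\mu,s)-a_2(\mu',s)|\le\rho^C|\mu-\mu'|+Ce^{-\rho^c}\qquad\text{for all large }\rho.
\end{equation}

\step{Step 3: Comparison with the surface}
Take $\rho=L^\kappa$. The model on $M$ lies between the Neumann model on the chart $S_r$ and the Dirichlet model on $S_\rho$. Since $s\ge s_0$, Proposition \ref{pr:local} applies. Together with \eqref{eq:DD}, it allows us to compute $\av{U_i(h_x)}$ in the Dirichlet square $S_{2\rho}$ with conformal factor $\sigma1_{S_\rho}$, up to a negligible error. The derivative bounds of Step 2 then give
\[
\av{U_i(h_x)}=\Phi_{i,\rho}(K(x))+O(\rho^CL^{-3})=a_i+b_iK(x)+O(\rho^CL^{-3}).
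\]
We integrate over $x$ and apply the Gauss--Bonnet theorem. For small $\kappa$, the total error is $O(L^{-1/2})$.
\end{proof}

\subsection{Removing the small mass}
Proposition \ref{pr:local} needs a mass in order to select one minimum of the cosine potential, so the range $s<s_0$ requires a separate argument. We use the principle, familiar from \cite{Leb,MMP}, that two ordered states are close if their interaction energies are close.

\begin{proof}[Proof of Proposition \ref{pr:small}]
Write $\av\cdot_0$ and $\av\cdot_*$ for the models with $s=0$ and $s=s_0$. For $\mu\in[\frac34,\frac32]$, put $E(\mu)=\log(\mathcal Z(\mu,s_0)/\Xi_M(\mu))$. Let $e_j$ be real orthonormal eigenfunctions of $-\Delta_M$ with eigenvalues $0=\lambda_0<\lambda_1\le\cdots$. Set $\phi_j=\phi(e_j)$ and
\begin{equation}\label{eq:X}
X=U_2(1)-|M|\bar\phi^2=\sum_{j\ge1}(\phi_j^2-\beta/\lambda_j)+\beta\int_M\mathfrak m.
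\end{equation}
We use the standard bounds $\#\{j\ge1:\lambda_j\le\lambda\}\le CL^2\lambda$ for $\lambda>0$, and $\sum_{\lambda_j\le\lambda}e_j(x)^2\le C\lambda$ for $\lambda\ge1$. Let $\zeta=L^{-1/20}$.

\step{Step 1: Jensen's inequality}
Summing over shifts of $\bar\phi$ by $2\pi\Z$ gives $E=\log\av{e^W}_0$, where
\[
W=-\frac{s_0}{2\beta}X+\log\sum_{k\in\Z}e^{-\frac{s_0|M|}{2\beta}(\bar\phi+2\pi k)^2}.
\]
Thus $\av W_0\le E\le\av W_*$. Since $s_0|M|\asymp L^{2\kappa}$, we obtain
\begin{equation}\label{eq:jensen}
-\frac{s_0}{2\beta}\big(\av X_0+|M|\av{[\bar\phi]^2}_0\big)\le E(\mu)\le-\frac{s_0}{2\beta}\av X_*+Ce^{-cL^{2\kappa}}.
\end{equation}

\step{Step 2: High modes and good fugacities}
Let $j\ge1$. In either model, the derivative of the action with respect to $\phi_j$ is
\[
V_j=\beta^{-1}(\lambda_j+s)\phi_j+\mu\int e_j\,\wick{\sin\phi}.
\]
Integration by parts and \eqref{eq:loc1} give
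\begin{equation}\label{eq:SD}
\av{\phi_jV_j}=1,\qquad\av{V_j^2}=\beta^{-1}(\lambda_j+s)+\mu\av{U_1(e_j^2)}\le\beta^{-1}(\lambda_j+C).
\end{equation}
By the Cauchy--Schwarz inequality and Lemma \ref{le:gin},
\[
\frac\beta{\lambda_j+C}\le\av{\phi_j^2}_*\le\av{\phi_j^2}_0\le\frac\beta{\lambda_j}.
\]
The modes with $\lambda_j>1/\zeta$ therefore contribute $O(L^2\zeta)$ to $\av X_0-\av X_*$. Also, since $\mathfrak m=O(\log L)$, both expectations of $X$ are $O(L^2\log L)$. Hence $E=O(L^{2\kappa}\log L)$.

By Lemma \ref{le:gin}, $E'(\mu)=\av{U_1(1)}_*-\av{U_1(1)}_0\ge0$. Call $\mu$ \emph{good} if $E'(\mu)\le L$. The bound on $E$ shows that every subinterval of $[\frac34,\frac32]$ of length $L^{-1/2}$ contains a good point.

\step{Step 3: Low modes}
Let $\ell\asymp L^{1/60}$ be a power of two. Dilate a fixed finite atlas of isothermal squares of $\Sigma$, chosen so that $0.9\le e^{2\sigma}\le1.1$ and so that the concentric squares of half the size cover $\Sigma$. In each chart, let $\Pi\phi$ be the function equal to $X_B$ on each $\ell$-box $B$. Gaussian domination and the Poincar\'e inequality on boxes show that $(\phi-\Pi\phi,f)$ is sub-Gaussian with variance at most $C\ell^2\|f\|_2^2$.

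By Corollary \ref{co:tail}(1), outside an event of probability $O(e^{-L^c})$, each chart has an integer $k$ with $|\Pi\phi-2\pi k|\le\ell^{-1/2}$. These integers agree, up to an event of similar probability. To see this, take for $f$ the normalized indicator of an overlap of two of the smaller squares, for which $\ell^2\|f\|_2^2\le C\ell^2L^{-2}$.

Now define $\Pi\phi$ on all of $M$ using a measurable partition subordinate to the smaller squares. Off the exceptional event, Bessel's inequality gives
\[
|M|[\bar\phi]^2+\sum_{0<\lambda_j<\zeta}\phi_j^2\le2\ell^{-1}|M|+2\sum_{\lambda_j<\zeta}(\phi-\Pi\phi,e_j)^2.
\]
On the exceptional event, we use the Cauchy--Schwarz inequality and Gaussian domination. The result is
\begin{equation}\label{eq:low}
|M|\av{[\bar\phi]^2}_0+\sum_{0<\lambda_j<\zeta}\av{\phi_j^2}_0\le CL^2(\ell^{-1}+\ell^2\zeta)\le CL^{2-1/60}.
\end{equation}

\step{Step 4: Intermediate modes}
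Let $I=\{j:\zeta\le\lambda_j\le1/\zeta\}$ and $f_x=\sum_{j\in I}\lambda_j^{-1}e_j(x)e_j$. Then $\|f_x\|_\infty^2+(f_x,Gf_x)\le C\zeta^{-4}$. The first identity in \eqref{eq:SD} gives
\begin{equation}\label{eq:mid}
\sum_{j\in I}\big(\av{\phi_j^2}_0-\av{\phi_j^2}_*\big)=\sum_{j\in I}\frac{s_0}{\lambda_j}\av{\phi_j^2}_*-\beta\mu\int_M\mathcal D(x)\,dx,
\end{equation}
where
\[
\mathcal D(x)=\av{\wick{\sin\phi(x)}\,\phi(f_x)}_0-\av{\wick{\sin\phi(x)}\,\phi(f_x)}_*.
\]
The first sum on the right of \eqref{eq:mid} is $O(s_0L^2\zeta^{-3})$.

To bound $\mathcal D$, use the form \eqref{eq:K} with $\nu_1$ the massive model and $\nu_2$ the massless one. Take $F=\sin u_\eps(x)$ and $F'=u(f_x)\cos u_\eps(x)$. Odd expectations vanish, so
\begin{align*}
\mathcal K(F,F)&=\tfrac12\big(\av{\cos\phi_\eps(x)}_*-\av{\cos\phi_\eps(x)}_0\big),\\
\mathcal K(F,F')&=\tfrac14\big(\av{\phi(f_x)\sin\phi_\eps(x)}_0-\av{\phi(f_x)\sin\phi_\eps(x)}_*\big),\\
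\mathcal K(F',F')&=\tfrac18\big\langle(\cos\phi^1_\eps(x)+\cos\phi^2_\eps(x))(\phi^2(f_x)^2-\phi^1(f_x)^2)\big\rangle.
\end{align*}
By Lemma \ref{le:loc}, $\eps^{-\alpha}\mathcal K(F',F')\le C\zeta^{-4}$. Apply the Cauchy--Schwarz inequality, first for $\mathcal K$ and then in $x$, and let $\eps\to0$. For good $\mu$ this yields
\[
\Big|\int_M\mathcal D\Big|\le C\zeta^{-2}\big(|M|E'(\mu)\big)^{1/2}\le CL^{8/5}.
\]

\step{Step 5: Conclusion}
For good $\mu$, Steps 2--4 give $0\le\av X_0-\av X_*\le CL^{2-1/60}$. Gaussian domination bounds the contribution of $\{|\bar\phi|>\pi\}$ to $\av{\bar\phi^2}_*$. Together with Lemma \ref{le:gin}(1) and \eqref{eq:low}, this gives
\[
\av{\bar\phi^2}_*\le C\av{1-\cos\bar\phi}_*+Ce^{-cL^{2\kappa}}\le CL^{-1/60}.
\]
Now \eqref{eq:jensen} and Proposition \ref{pr:curv} show that, for good $\mu$,
\[
E(\mu)=-\frac{s_0}{2\beta}a_2(\mu,s_0)|M|+O(L^{2\kappa-1/60}).
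\]
A general $\mu\in[\frac78,\frac54]$ lies between two good points at distance at most $L^{-1/2}$ from it. Since $E$ is increasing, \eqref{eq:lip} with $\rho=L^\kappa$ extends the estimate to $\mu$.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Integrate \eqref{eq:derivs} from $(0,1)$ to $(1,1)$, and then to $(1,s_0)$. By Lemma \ref{le:gauss} and Propositions \ref{pr:curv} and \ref{pr:small},
\begin{equation}\label{eq:AB}
\log\Xi_M(1)-\frac12\log\frac{\beta\,{\det}'(-\Delta_M)}{2\pi|M|}=A(L)|M|+B(L)\chi+O(L^{-\gamma}),
\end{equation}
where $\gamma=1/120$ and the functions $A,B$ do not depend on $\Sigma$.

The error is uniform over the surfaces $t\Sigma$ with $1\le t\le2$. Thus \eqref{eq:AB} applies to $tL\Sigma$ in two ways, with dilation factor $L$ or $tL$. Taking $\Sigma$ to be a torus gives $A(tL)-A(L)=O(L^{-2-\gamma})$. Taking a sphere then gives $B(tL)-B(L)=O(L^{-\gamma})$. Summing over dyadic scales, there are constants $\mathfrak p,\mathfrak q$ with
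\[
A(L)=\mathfrak p+O(L^{-2-\gamma}),\qquad B(L)=\mathfrak q+O(L^{-\gamma}).
\]
Finally, the spectral zeta function of $\Sigma$ takes the value $\chi/6-1$ at zero \cite{OPS}. Hence
\[
\frac{{\det}'(-\Delta_M)}{|M|}=L^{-\chi/3}\,\frac{{\det}'(-\Delta_\Sigma)}{|\Sigma|},
\]
and the theorem follows.
\end{proof}

\section{The sum rule -- Proof of Theorem \ref{th:sum}}\label{sec:sum}

We compute the curvature coefficient $b_1(1,0)$ in two ways, once from Theorem \ref{th:main} and once from its definition in the plane. By scaling, we may take $\mu=1$ in the statement of the theorem.

\step{The computation on closed surfaces}
For $\mu$ near one, \eqref{eq:derivs} and Propositions \ref{pr:curv} and \ref{pr:small} give
\[
\log\frac{\Xi_M(\mu)}{\Xi_M(1)}=\tilde A(L,\mu)|M|+2\pi\chi\int_1^\mu b_1(\mu',s_0)\,d\mu'+o(1),
\]
with $\tilde A$ independent of $\Sigma$. By \eqref{eq:scale} and Theorem \ref{th:main}, the left side also equals
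\[
\mathfrak p\,(\mu^{2/(2-\alpha)}-1)|M|-\frac{\chi\log\mu}{6(2-\alpha)}+o(1).
\]
Subtract these identities for a sphere and a torus of equal area, let $L\to\infty$, and use the continuity of $b_1$. We find
\begin{equation}\label{eq:b1}
b_1(1,0)=-\frac1{12\pi(2-\alpha)}.
\end{equation}
This holds for every choice of the function $h$ used to define $b_1$.

\step{The computation in the plane}
By the Coulomb expansion, $\mathsf n$ and $\mathsf T$ are the limiting mean and covariance of $\wick{\cos\phi}$ in Dirichlet squares. The function $\mathsf T$ is even. It is also nonnegative, because the mean increases with the fugacity.

For $r\ge2\rho$, let $\Phi_{\rho,r}$ be defined by \eqref{eq:Phi} with $i=1$ and $(\mu,s)=(1,0)$, but on the Dirichlet square $S_r$. By \eqref{eq:DD}, $|\Phi_{\rho,r}-\Phi_{1,\rho}|\le Ce^{-\rho^c}$. Only the fugacity varies with $K$, so \eqref{eq:loc1} gives $|\Phi_{\rho,r}''|\le\rho^C$ uniformly in $r$. Hence $b_1(1,0)=\lim_\rho\lim_r\Phi_{\rho,r}'(0)$. Using $\int h_1=0$ and monotone convergence in $\rho$, we obtain
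\[
b_1(1,0)=\frac{\alpha\,\mathsf n}4\int h(y)|y|^2dy-\frac{2-\alpha}4\iint h(y)\,\mathsf T(z-y)\,|z|^2\,dy\,dz.
\]
In particular, $\int(1+|x|^2)\mathsf T<\infty$. Since $\mathsf T$ is even,
\[
b_1(1,0)=\frac14\Big(\alpha\,\mathsf n-(2-\alpha)\int\mathsf T\Big)\int h(y)|y|^2dy-\frac{2-\alpha}4\int|x|^2\,\mathsf T(x)\,dx.
\]
By \eqref{eq:b1}, the left side does not depend on $h$, so the bracket vanishes. This is the first identity of the theorem. The second then follows from \eqref{eq:b1}.\qed

\appendix

\section{Proof of the Onsager bounds}\label{app:ons}

We prove Lemma \ref{le:ons}, using the nearest neighbor graphs of \cite{GP,JSW}.

The expectation in \eqref{eq:ons} is a Gaussian characteristic function, so it is nonnegative. Condition on the field outside the disjoint discs $B(x_j,\varrho_j/2)$ with $\varrho_j>2\eps$. In each of these discs, what remains is an independent Dirichlet field. Its circle average has variance $2\alpha\log(\varrho_j/\eps)+O(1)$, and bounded covariance with $\phi(f)$. Each such $j$ therefore contributes at most $C\varrho_j^{-\alpha}$. For the other indices, $\eps^{-\alpha}\le C\varrho_j^{-\alpha}$. This proves the first bound.

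The discs $B(x_j,\varrho_j/2)$ are disjoint, so $\sum\varrho_j^2\le C$. At a cost of $e^{Cn}$, we may therefore replace each $\varrho_j^{-\alpha}$ by $\varrho_j^{-\alpha}e^{-n\varrho_j^2}$. Call $j$ a root if $\varrho_j=\min(1,d(x_j,\partial D))$. Otherwise, draw an arrow from $j$ to its nearest neighbor. Outside a null set, each component of this graph is a tree directed towards a root or towards a cycle of length two.

Suppose there are $k$ cycles and $m$ further arrows. There are at most $3^nn^{k+m}$ such graphs. For a fixed graph, we drop the geometric constraints and integrate starting from the leaves. The contributions are as follows:
\begin{itemize}
\item a single arrow gives at most $C\int|y|^{-\alpha}e^{-n|y|^2}dy\le Cn^{\alpha/2-1}$;
\item a cycle gives at most $C\int|y|^{-2\alpha}e^{-n|y|^2}dy\le Cn^{\alpha-1}$;
\item a root gives at most $\int_D\min(1,d(x,\partial D))^{-\alpha}dx\le C$.
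\end{itemize}
Since $2k+m\le n$, the total is at most $C^nn^{\alpha n/2}$.

If $x_1$ is fixed, we integrate its component towards the vertex $1$, as in \cite{KVW}. Single arrows and cycles contribute as before. If this component has a root $j\ne1$, the weight of the root is integrated together with one arrow. The resulting integral
\[
\int_D\min(1,d(x,\partial D))^{-\alpha}\,d(x,y)^{-\alpha}\,dx
\]
is bounded uniformly in $y$, because $\alpha<1$. We lose at most a factor $n$, which is absorbed into $C^n$.\qed

\section{A Gaussian computation}\label{app:gauss}

We prove Lemma \ref{le:gauss}. By \eqref{eq:X},
\[
\log\mathcal Z(0,1)=\frac12\log\frac\beta{2\pi|M|}-\frac12\mathcal R,\qquad
\mathcal R=\sum_{j\ge1}\Big(\log\big(1+\lambda_j^{-1}\big)-\lambda_j^{-1}\Big)+\int_M\mathfrak m.
\]
Let $\Theta(t)=\sum_{j\ge1}e^{-t\lambda_j}$. The sum in $\mathcal R$ equals $\int_0^\infty(1-e^{-t}-t)\Theta(t)\frac{dt}t$. The short time expansion of the heat kernel gives
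\[
\int_M\mathfrak m=\lim_{\tau\to0}\Big(\int_\tau^\infty\Theta(t)\,dt+\frac{|M|}{4\pi}\log\tau\Big)+c'|M|,
\]
with an absolute constant $c'$. Thus, up to an absolute multiple of $|M|$, the quantity $\mathcal R$ is the finite part of $\int_0^\infty(1-e^{-t})\Theta(t)\frac{dt}t$. By the Mellin representation of the two zeta functions,
\[
\mathcal R=\log\det(1-\Delta_M)-\log{\det}'(-\Delta_M)+c''|M|,
\]
with $c''$ absolute. By scaling the heat trace expansion of $\Sigma$, for all $t>0$,
\[
1+\Theta(t)=\frac{|M|}{4\pi t}+\frac\chi6+O(tL^{-2}).
\]
Near $z=0$, the zeta function of $1-\Delta_M$ is therefore $\frac{|M|}{4\pi(z-1)}+\frac\chi6+O(|z|L^{-2})$. Hence $\log\det(1-\Delta_M)=\frac{|M|}{4\pi}+O(L^{-2})$, which proves the lemma.\qed

\end{document}
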